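# Ultrametricity in the Edwards-Anderson Model on an Amorphous Lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove ultrametricity for the Gaussian Edwards-Anderson model on the Poisson–Delaunay lattice, in every dimension $d\ge3$ and at every positive temperature. The model has nearest-neighbor couplings only, with no dilution and no perturbation. In infinite volume the link overlap and the standard overlap obey the mean field triangle law, and frustrated triples have probability zero. Each overlap determines the other wherever the standard overlap is nonzero. The case of the cubic lattice remains open.

> ἁρμονίη ἀφανὴς φανερῆς κρείττων
> *Heraclitus, Fragment 54 ("A hidden joint is stronger than a visible one")*

In mean field spin glasses ultrametricity is now a theorem. Of the three overlaps among three equilibrium configurations the two smallest coincide, so that the states fall into nested families [1]. Panchenko [2] deduced this from the Ghirlanda–Guerra identities [3] for all functions of the overlap. These identities are usually enforced by a multi-spin perturbation. Aronow and Lopatto [4] recently obtained them for the Sherrington–Kirkpatrick model itself.

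For short-range systems the question is still debated. Contucci, Giardinà, Giberti, Parisi and Vernia [5] simulated the cubic $\pm J$ model and reported ultrametricity of both overlaps, absence of frustrated triples, and overlap equivalence. Smaller systems had suggested the opposite [6], and Jörg and Krzakala [7] found similar signals in two dimensions, where no ordered phase is expected.

On the rigorous side, the unperturbed model satisfies the identities that are linear in the link overlap [8], and it is stochastically stable in infinite volume [9]. Ultrametricity was obtained in [10] after adding perturbation terms. It was obtained in [11] without them, for local overlaps in the limit $d\to\infty$.

In this letter we keep the dimension fixed and the Hamiltonian unperturbed, and prove the properties tested in [5]. We work on the Poisson–Delaunay lattice, the standard nearest-neighbor model of an amorphous solid (see [12] for the three-dimensional ferromagnet). The result falls short of the full problem in three respects:

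- It does not cover the cubic lattice or $\pm J$ couplings.
- Overlaps are measured in large windows after the volume has been sent to infinity, and not over the whole box.
- It does not decide whether the overlap distribution is nontrivial.

An exchangeable triple $(c_{12},c_{13},c_{23})$ with marginal $P$ has the *mean field law* if two conditions hold. Its two smallest entries are equal almost surely, and the conditional law of $c_{13}$ given $c_{12}$ is $\frac12P+\frac12\delta_{c_{12}}$. These conditions determine the law. Indeed, with $p(a)=P([a,\infty))$ and $a\ge b\ge c$, they give
$$
\mathrm{Prob}(c_{12}\ge a,\ c_{13}\ge b,\ c_{23}\ge c)=\tfrac12\,p(a)\,\bigl(1+p(b)\bigr). \tag{1}
$$
When $P$ has no atoms this is formula (1) of [5], with weight $1/4$ on equilateral triangles and $3/4$ on the other isosceles ones.

We now define the model. Let $\omega$ be a Poisson process of unit intensity in $\mathbb R^d$. A *witness* of a pair of its points is a closed ball that has both on its boundary and contains no other point of $\omega$. The pairs that have a witness are the edges of the Delaunay graph $D(\omega)$. They are the pairs whose Voronoi cells share a facet. This graph is almost surely connected and has finite mean degree [13].

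The edges carry independent standard Gaussian couplings $J_e$. For a cube $V$ the Hamiltonian, with free boundary conditions, is
$$
H_V(\sigma)=-\sum_{e\subset V}J_e\sigma_e,\qquad \sigma_A=\prod_{x\in A}\sigma_x,\quad \sigma_x=\pm1. \tag{2}
$$
We write $\mathbb E_V$ for the average over the disorder $(\omega,J)$ and over independent replicas $\sigma^1,\sigma^2,\dots$ at inverse temperature $\beta$.

An edge is *inside* a region $S$ if it has a witness contained in $S$. This property depends only on $\omega\cap S$. The *disorder in $S$* consists of $\omega\cap S$ and the couplings of the edges inside $S$. A function is *local* if it depends only on the disorder and the spins in a bounded region. We write $B_R$ for the closed ball of radius $R$ about the origin.

Take $V=z+[-L,L]^d$ with $z$ uniform in $[-L,L]^d$, and set the spins outside $V$ to $+1$. A *limit state* is a subsequential limit, as $L\to\infty$, of the joint law of disorder and replicas. To construct one, label the points by their distance from the origin, and take weak-$*$ limits in $L^\infty$ of the countably many spin correlations conditioned on the disorder. Expectations of all bounded measurable local functions then converge.

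A limit state is translation invariant, exchangeable in the replicas, and invariant under reversal of any one replica. It is the replica description of a metastate, as in [9]. Its expectation is denoted by $\mathbb E$.

Let $Q^{(r)}(\sigma,\tau)$ be the mean of $\sigma_e\tau_e$ over the edges inside $[-r,r]^d$. Let $q^{(r)}(\sigma,\tau)$ be the mean of $\sigma_x\tau_x$ over the points of this window. Empty means are zero. By the ergodic theorem these converge in $L^1$, as $r\to\infty$, to the *link overlap* $Q$ and the *standard overlap* $q$. Subscripts indicate replicas.

**Theorem.** *Let $d\ge3$ and $0<\beta<\infty$. The following hold in every limit state.*

- ***Identities.*** *Let $P$ be the law of $c=(Q,|q|)$. Given the disorder and $\sigma^1,\dots,\sigma^n$, the law of $c_{1,n+1}$ is*
$$
\frac1n\Bigl(P+\sum_{l=2}^n\delta_{c_{1l}}\Bigr). \tag{3}
$$
*The law $P$ is the same for all limit states.*
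- ***Link overlap.*** *We have $Q\ge0$, and $(Q_{12},Q_{13},Q_{23})$ has the mean field law.*
- ***Standard overlap.*** *The triple $(|q_{12}|,|q_{13}|,|q_{23}|)$ has the mean field law, and $q_{12}q_{13}q_{23}\ge0$ almost surely.*
- ***Equivalence.*** *Almost surely $|q|$ is a deterministic nondecreasing function of $Q$. On the event $q\neq0$, $Q$ is a deterministic nondecreasing function of $|q|$.*

*Moreover, form the test variables of [5] from the window overlaps of three replicas:*
$$
X=\mathrm{med}\,Q^{(r)}_{ij}-\min Q^{(r)}_{ij},\qquad 
\tilde x=\mathrm{med}\,|q^{(r)}_{ij}|-\mathrm{sign}\bigl(q^{(r)}_{12}q^{(r)}_{13}q^{(r)}_{23}\bigr)\min|q^{(r)}_{ij}| .
$$
*Then $\lim_{r\to\infty}\limsup_{L\to\infty}\mathbb E_V(X+\tilde x)=0$.*

The proof rests on one observation. With positive probability the lattice contains a patch of very close points that transmits the surrounding interactions almost unchanged, while one of its edges computes a prescribed product of spins. The linear identities for such edges are the nonlinear identities for the overlap.

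Several ingredients are borrowed. Simulating multi-spin terms by auxiliary Ising spins is a known device [14]. Log-concavity of the disorder given one replica is used in [11,15], and [11] also extracts nonlinear identities from a rare local event. Lemma 1 below is a form of single-replica equivalence [16]. The passage from identities to geometry follows Panchenko [2,17]. The new step is the refinement of the lattice in Lemmas 2 and 3.

We need a class of overlaps closed under products. A *kernel* is a function
$$
k(\sigma,\tau)=\sum_{A\subset\omega\cap B_R}g_A\,\sigma_A\tau_A ,
$$
where the $g_A\ge0$ are functions of the disorder in $B_R$ and $\sum_Ag_A\le C$. It is *even* or *odd* if all the sets that occur have that parity. An even or odd *overlap* is a translation invariant function $K(\sigma^1,\sigma^2)$ that is an $L^1$ limit of kernels of that parity with a common bound $C$.

The matrix $(K_{ll'})$, with $C$ on the diagonal, is positive semidefinite. Sums of overlaps of equal parity are overlaps. So are products, with the parities adding. In particular $Q$ is even and $q$ is odd.

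For a bounded local function $u$, let $u_x$ be its translate by $x$. Let $\bar u=\lim_{W\uparrow\mathbb R^d}|W|^{-1}\int_Wu_x\,dx$ be its spatial average along cubes. If $k$ is a kernel then $\bar k$ is an overlap. Averaging contracts $L^1$ and fixes invariant functions, so every overlap is an $L^1$ limit of such averages.

**Proposition.** *Let $K$ be an even overlap, and let $F$ be a bounded function of the disorder and of $\sigma^1,\dots,\sigma^n$. Then*
$$
n\,\mathbb E[FK_{1,n+1}]=\mathbb E F\;\mathbb E K_{12}+\sum_{l=2}^n\mathbb E[FK_{1l}]. \tag{4}
$$
*If $k$ is an even kernel, $\mathbb E\,k(\sigma^1,\sigma^2)$ does not depend on the limit state.*

The proof takes three lemmas.

**Lemma 1 (one replica).** *Let $u$ be a bounded function of the disorder and of one replica in $B_R$. Suppose its gradient in the couplings is bounded in Euclidean norm. Then $\bar u$ is almost surely equal to a constant $c(u)$, the same in all limit states.*

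*Proof.* Tile a cube $W\subset V$ with cubes $C_i$ of side $\ell$. Let $\Delta$ be the set of edges of $V$ that have an end in $W$ and are not inside any $C_i$. Every edge has a bounded witness and the mean degree is finite. Hence $\mathbb E|\Delta|\le\delta(\ell)|W|$, where $\delta(\ell)\to0$.

Fix $\omega$, with $N$ points in $V$, and put $\tilde J_e=J_e\sigma_e$. The partition function satisfies $Z(J)=Z(\tilde J)$. Therefore $\sigma$ is uniform and independent of $\tilde J$, whose law is
$$
\nu(d\tilde J)=2^N\,\frac{e^{\beta\sum_e\tilde J_e}}{Z(\tilde J)}\,\gamma(d\tilde J),
$$
with $\gamma$ the standard Gaussian measure. Let $\nu^0$ be the same law when the edges of $\Delta$ are omitted from the Hamiltonian. Then $d\nu/d\nu^0\le\exp(2\beta\sum_{e\in\Delta}|\tilde J_e|)$. Since $|\tilde J_e|=|J_e|$, the relative entropy of $\nu$ with respect to $\nu^0$ is at most $2\beta|\Delta|$.

Let $U$ be the integral of $u_x$ over those $x$ for which $x+B_R$ lies in a single $C_i$. For fixed $\omega$ and $\sigma$, the Cauchy–Schwarz inequality gives
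$$
|\nabla U|^2\le|B_R|\int_W|\nabla u_x|^2dx\le C|W|=:\Lambda^2 .
$$
Put $U^0=\int U\,d\nu^0$. Since $\log Z$ is convex, $\nu^0$ has a log-concave density with respect to $\gamma$. For such a measure the Bakry–Émery and Herbst bounds [18] give $\int e^{s(U-U^0)}d\nu^0\le e^{s^2\Lambda^2/2}$ for all real $s$. The entropy inequality, optimized in $s$, then yields
$$
\int|U-U^0|\,d\nu\le\Lambda\sqrt{4\beta|\Delta|+2\log2}.
$$

Under $\nu^0$ the cubes $C_i$ are decoupled. So $U^0$, as a function of $(\omega,\sigma)$, is a sum of bounded i.i.d. variables, one for each cube. Their mean $\ell^dc_\ell$ depends only on $u$ and $\ell$. The region omitted from $U$ has volume at most $2dR|W|/\ell$.

Let $L\to\infty$ and then $W\uparrow\mathbb R^d$. We obtain $\mathbb E|\bar u-c_\ell|\le C'(\sqrt{\delta(\ell)}+1/\ell)$ in every limit state. Now let $\ell\to\infty$. ∎

We use one elementary fact about empty balls. Let $\mathcal A_\rho$ be the event that every open ball of radius $\rho$ centered in $B_{4\rho}$ contains a point of $\omega$. It depends on $\omega\cap B_{5\rho}$, and a covering argument shows that it fails with probability at most $Ce^{-c\rho^d}$. On $\mathcal A_\rho$, a ball that meets $B_{3\rho}$ and has no point of $\omega$ in its interior has radius less than $\rho$. In particular, almost surely only finitely many edges have a witness meeting a given bounded set.

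**Lemma 2 (refinement).** *The following holds for almost every $\omega$. Let $G$ be obtained from $D(\omega)$ by adding finitely many vertices and edges, parallel edges being allowed. For some $N$ there is a nonempty open set of $y\in(\mathbb R^d)^N$ such that $D(\omega\cup y)$ contains a subdivision of $G$. In it the points of $\omega$ represent themselves, all other vertices belong to $y$, and only finitely many edges are subdivided.*

*Proof.* Choose a finite connected set $S\subset\omega$ containing every point of $\omega$ at which a new edge ends. Assign all new vertices to one point $s\in S$. Give each new edge a *route*, namely a walk in $S$ between the locations of its ends. An old edge with an end in $S$ is its own route.

For each step $uv$ of each route choose the center $c$ of a witness of $uv$. These centers can all be taken different, because the possible centers form an open subset of the bisecting hyperplane. If $v\in S$, call $\theta=(c-v)/|c-v|$ the *port* of this step at $v$. The ports at $v$ are distinct, since a ray from $v$ meets the boundary of its convex Voronoi cell at most once.

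For each $v\in S$ draw a graph in the closed unit ball. Its vertices are the origin (standing for $v$), the ports at $v$, and also the new vertices if $v=s$. Its arcs are the pieces of the routes at $v$. Thus an arc joins two consecutive ports of a route, a port and an end of its route, or the two ends of a route with no steps. Since $d\ge3$, the arcs can be drawn as polygonal lines without crossings.

Treat the corners as vertices too. On each segment mark the two points at a small common distance $a$ from its ends. The remaining middle portions are disjoint compact segments, and we subdivide them finely. Let $C_v$ be the resulting finite set of points. For two consecutive points of $C_v$, the ball having them as a diameter contains no other point of $C_v$. For a middle piece this follows from the fineness. For an end piece it holds because all other points are at distance at least $a$ from the end vertex.

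Now replace each $v\in S$ by the cluster $v+\delta C_v$. For small $\delta$ three things hold.

First, consecutive points of a cluster are adjacent, since their witnesses shrink to $v$.

Second, old edges with no end in $S$ survive. Each has a witness at positive distance from $S$, and only finitely many have a witness within distance one of $S$.

Third, each step $uv$ produces an edge between $\hat v=v+\delta\theta$ and the corresponding point $\hat u$, where $\hat u=u$ if $u\notin S$. To see this, take $c'=c+O(\delta)$ equidistant from $\hat u$ and $\hat v$. For $z\in C_v\setminus\{\theta\}$,
$$
|c'-v-\delta z|^2-|c'-\hat v|^2=2\delta\,|c-v|\,(1-z\cdot\theta)+O(\delta^2)>0 .
$$
The same holds at $u$, and all other points stay at positive distance from the original witness. So the ball centered at $c'$ through $\hat u$ and $\hat v$ is a witness.

These edges form the required subdivision. They are guaranteed by finitely many strict inequalities, which persist when the added points move slightly. ∎

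A *site kernel* involves only singletons $A$. A *smooth edge kernel* has the form $\sum_e\psi_e\sigma_e\tau_e$, summed over the edges inside some $B_R$, with the following properties. The weights $\psi_e\ge0$ vanish if $B_R$ holds more than a fixed number of points, or if $|J_e|$ exceeds a fixed bound. Their derivatives of order at most two in the couplings are uniformly bounded.

**Lemma 3 (simulation).** *For every even kernel $k$ and every $\varepsilon>0$ there is a smooth edge kernel $h$ such that $\mathbb E|\bar k-\bar h|\le\varepsilon$ in all limit states. For odd $k$ the same holds with a site kernel $h$.*

*Proof.* Truncate the number of points and mollify the coefficients in the couplings. This changes $k$ by an arbitrarily small amount in $L^1$, uniformly in the state. By linearity we may then assume $k=g\,\sigma_A\tau_A$. Here $A=A(\omega)$ has bounded size, $0\le g\le1$, and $g$ has bounded derivatives of order at most two. We treat the even case first.

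*The circuit.* Write $\sigma_A=\sigma_{a_0}\sigma_{a_1}\cdots\sigma_{a_s}$ with $s$ odd. If $A$ is empty, let $a_0=a_1$ be the point nearest the origin. Introduce new spins $t_0,\dots,t_m$, where $m\ge1$ and $2^{m+1}>s$, and the penalty
$$
\Pi=\Bigl(\sum_{i=1}^s\sigma_{a_i}-\sum_{j=0}^m2^jt_j\Bigr)^2 . \tag{5}
$$
Every odd integer of modulus less than $2^{m+1}$ has exactly one representation $\sum_j2^jt_j$. So for each $\sigma$ exactly one $t$ gives $\Pi=0$. Reduction modulo $4$ shows that this $t$ has $t_0=\pm\sigma_{a_1}\cdots\sigma_{a_s}$, with a sign depending only on $s$.

Up to a constant, $\Pi$ is a pair Hamiltonian. Add its edges to $D(\omega)$, together with a *probe* edge $t_0a_0$.

*Localization.* Take $\rho$ larger than the range of $k$, and put $R=5\rho$. Call an edge *near* if it has an end in $B_{3\rho}$. Suppose that $\mathcal A_\rho$ holds and $y\in B_\rho^N$. Then the near edges of $\omega$ and of $\omega\cup y$ are inside $B_R$. All other edges are common to the two graphs, because a witness that meets $B_\rho$ lies in $B_{3\rho}$.

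Call $y$ *good* if the near edges of $\omega\cup y$ contain a subdivision, as in Lemma 2, of the graph formed by the near edges of $\omega$ and the added edges. On $\mathcal A_\rho$ this depends only on $y$ and $\omega\cap B_R$. By Lemma 2 we can choose $\rho$, and then $M$, so that the following event $\mathcal G$ has probability at least $1-\varepsilon$:

- $\mathcal A_\rho$ holds, and $B_R$ contains at most $M$ points;
- for some $N\le M$, the good $y\in B_\rho^N$ have Lebesgue measure at least $1/M$.

On $\mathcal G$ take the least such $N$, and let $f(\omega,\cdot)$ be the uniform probability density on the good $y$. Put $f=0$ in all other cases.

*The couplings.* For each good $y$ select a subdivision by a fixed measurable rule, and distinguish one edge on each of its paths. On a path representing an old edge, the distinguished edge is *free*: its coupling stands for the old coupling. Every other near edge of $\omega\cup y$ receives a target value:

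- On a path representing a term of $\Pi$, the distinguished edge gets $\lambda_1$ times the coefficient of that term in $-\Pi$.
- On the path representing the probe, the distinguished edge $e^*$ gets $0$.
- The other edges of the paths get $\lambda_2$.
- Unused near edges get $0$.

Let $\chi\ge0$ be a product of smooth bumps in these constrained couplings, supported within $\eta$ of the targets and normalized to have Gaussian mean one.

Choose $b$ so that the at most $M^2$ free couplings lie in $[-b,b]$ with probability at least $1-\varepsilon$. Fix such couplings and the spins on $\omega$, and sum the Boltzmann factor of the near edges over the spins on $y$. Take three successive limits, discarding factors that do not depend on the spins. As $\eta\to0$, the unused edges drop out. As $\lambda_2\to\infty$, each path becomes a single edge with its distinguished coupling. As $\lambda_1\to\infty$, only the unique zero of $\Pi$ survives.

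What remains is the Boltzmann factor of the near edges of $\omega$, and in the surviving terms $\sigma_{e^*}=\pm\sigma_A$. The convergence is uniform, since finitely many graphs occur and the free couplings are bounded. The factor from the other edges is the same for $\omega$ and for $\omega\cup y$.

We can therefore fix $\lambda_1$, then $\lambda_2$, then $\eta$ so that the following holds on the support of $\chi$, for every $V\supset B_R$. The Gibbs law of $(\sigma|_\omega,\sigma_{e^*})$ on $\omega\cup y$ is within $\varepsilon$, in total variation, of the Gibbs law of $(\sigma,\pm\sigma_A)$ on $\omega$.

*The kernel.* On a configuration $\omega'$ define
$$
h=\sum_{N\le M}\ \sum_{y}f(\omega'\setminus y,\,y)\;\chi\;g\;\sigma_{e^*}\tau_{e^*}. \tag{6}
$$
The inner sum runs over ordered $N$-tuples of distinct points of $\omega'$. The factor $g$ is evaluated on $\omega'\setminus y$ with the free couplings. This is a smooth edge kernel.

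Let $F$ be a bounded local function of two replicas and the disorder, whose region is disjoint from $B_R$. We apply the multivariate Mecke formula [19],
$$
\mathbb E\sum_y\Phi(\omega'\setminus y,y)=\int\mathbb E\,\Phi(\omega,y)\,dy .
$$
It expresses $\mathbb E_V[Fh]$ as an average of Gibbs expectations on $\omega\cup y$. In this average $\omega$ is Poisson, restricted to $\mathcal G$, and $y$ has the probability density $f$. The constrained couplings have the probability law $\chi\,d\gamma$. All other couplings are independent standard Gaussians indexed by the edges of $D(\omega)$. The sign in $\pm\sigma_A$ cancels between the two replicas, and we obtain
$$
|\mathbb E_V[Fh]-\mathbb E_V[Fk]|\le7\varepsilon\|F\|_\infty .
$$
The possibly large size of $h$ does not enter this bound.

For any local $F$, the same bound holds for the translates $h_x$ and $k_x$ when $x$ is outside a bounded set. Let $L\to\infty$ and average over $x$. This gives $|\mathbb E[F(\bar h-\bar k)]|\le7\varepsilon\|F\|_\infty$ for local $F$, and hence for all bounded $F$. So $\mathbb E|\bar h-\bar k|\le7\varepsilon$.

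In the odd case take $A=\{a_1,\dots,a_s\}$, omit the probe, and use the site representing $t_0$ in place of $e^*$. ∎

*Proof of the Proposition.* By Lemma 3 it suffices to treat $K=\bar h$, where $h=\sum_e\psi_e\sigma_e\tau_e$ is a smooth edge kernel. We may also take $F$ local. The function
$$
u(\sigma)=\sum_e\Bigl[\beta^{-1}\bigl(J_e\psi_e-\partial_{J_e}\psi_e\bigr)\sigma_e-\psi_e\Bigr]
$$
satisfies the hypotheses of Lemma 1. Suppose that $x+B_R$ lies in $V$ and is disjoint from the region of $F$. Gaussian integration by parts gives
$$
\mathbb E_V[F\,u_x(\sigma^1)]=\mathbb E_V\Bigl[F\Bigl(\sum_{l=2}^nh_x(\sigma^1,\sigma^l)-n\,h_x(\sigma^1,\sigma^{n+1})\Bigr)\Bigr].
$$
Let $L\to\infty$ and average over $x$. By Lemma 1,
$$
c(u)\,\mathbb EF=\mathbb E\Bigl[F\Bigl(\sum_{l=2}^nK_{1l}-nK_{1,n+1}\Bigr)\Bigr].
$$
The choice $n=1$, $F=1$ shows that $c(u)=-\mathbb EK_{12}$, and (4) follows. Neither $c(u)$ nor the kernel of Lemma 3 depends on the limit state, which proves the last assertion. ∎

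Products of even overlaps are even overlaps. So (4) holds for all monomials in finitely many even overlaps, and (3) holds for any finite vector of them. The moments of $(Q,q^2)$ are limits of expectations of even kernels, so $P$ does not depend on the state. This proves the first item of the Theorem.

To pass to the geometry we use Panchenko's duplication property [2]. We need it for general events, so we include a counting proof.

**Lemma 4 (duplication).** *Let $T$ be an even overlap. Let $E$ be an event of positive probability for the first $n\ge2$ replicas, on which $T_{ln}<t$ for all $l<n$. Then for every $\kappa$ the following has positive probability. Each of the replicas $n,\dots,n+\kappa-1$ satisfies $E$ in place of replica $n$, and $T<t$ between any two of them.*

*Proof.* Put $m=\mathrm{Prob}(T_{12}<t)$, which is positive. Suppose that replica $n$ has $T<t$ with all the others among the first $j$. By (3), it also has $T<t$ with replica $j+1$ with conditional probability $(j-1+m)/j$. Hence the probability that $E$ holds and $T_{ln}<t$ for all $l\le N$, $l\ne n$, equals
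$$
\mathrm{Prob}(E)\prod_{j=n}^{N-1}\Bigl(1-\frac{1-m}{j}\Bigr)\ge cN^{m-1}.
$$
By exchangeability, the expected number of indices in $\{n,\dots,N\}$ with this property is at least $c(N-n+1)N^{m-1}$. This diverges as $N\to\infty$. So for large $N$ there are $\kappa$ such indices with positive probability, and we relabel them. ∎

We begin with the link overlap, and argue for any even overlap $K$. If $K_{12}<t<0$ had positive probability, Lemma 4 would give arbitrarily many replicas with mutual overlaps below $t$. This contradicts positive semidefiniteness, so $K\ge0$.

Let $(a_{12},a_{13},a_{23})$ be in the support of the law of the triple, with $a_{23}=c$ the largest entry. Start from the event that the triple is within $\varepsilon$ of this point. Apply Lemma 4 to each of the three replicas in turn, with $T=K$ and $t=c+\varepsilon$. We obtain three groups of $\kappa$ replicas. Overlaps between groups $i$ and $j$ are within $\varepsilon$ of $a_{ij}$, and overlaps within a group are below $c+\varepsilon$.

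Represent their overlap matrix by vectors, and let $b_1,b_2,b_3$ be the barycenters of the groups. Then
$$
|b_i|^2\le c+\varepsilon+O(1/\kappa),\qquad |b_i\cdot b_j-a_{ij}|\le\varepsilon\quad(i\ne j). \tag{7}
$$
It follows that $|b_2-b_3|^2\le4\varepsilon+O(1/\kappa)$. Take the scalar product of $b_2-b_3$ with $b_1$, and let $\kappa\to\infty$ and $\varepsilon\to0$. We get $a_{12}=a_{13}$. So every even overlap is ultrametric. Together with (3) for $n=2$, this gives the mean field law for $Q$.

We turn to the standard overlap. Let $(a_{12},a_{13},a_{23})$ be in the support of the signed triple, with $c=|a_{23}|>0$ the largest modulus. Repeat the construction with $T=q^2$ and $t=(c+\varepsilon)^2$, applied to the event that the *signed* triple is within $\varepsilon$ of this point. The matrix $(q_{ll'})$ is positive semidefinite, so (7) holds again.

Now $b_2-\mathrm{sign}(a_{23})\,b_3$ tends to zero, and therefore $a_{12}=\mathrm{sign}(a_{23})\,a_{13}$. This gives both
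$$
|a_{12}|=|a_{13}|\qquad\text{and}\qquad a_{12}a_{13}a_{23}=c\,a_{13}^2\ge0 .
$$
With (3), the third item of the Theorem follows. By the reversal symmetry, the signed triple is distributed as $(\epsilon_i\epsilon_j|q_{ij}|)$ with independent fair signs $\epsilon_i$. This is the form proposed in [5].

For the equivalence of the overlaps we first recall the synchronization argument of [17,20]. Let $K,K'$ be even overlaps. Suppose that their joint support contains points $(a,b)$ and $(a',b')$ with $a<a'$ and $b>b'$. By (3), with positive probability the pair $12$ takes values near the first point and the pair $13$ near the second. Ultrametricity of $K$ and of $K'$ then forces the pair $23$ to be near $(a,b')$. This violates ultrametricity of $K+K'$.

The joint support is therefore monotone. In particular,
$$
K\ \text{ is a deterministic function of }\ K+K'. \tag{8}
$$

Let $h$ be a smooth edge kernel. Collecting the terms of each edge gives
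$$
\bar h=\lim_{W}\,|W|^{-1}\sum_{e\text{ inside }W}w_e\,\sigma_e\tau_e ,
$$
with bounded local weights $w_e\ge0$. For small $\alpha>0$, the difference $Q-\alpha\bar h$ is thus a limit of edge averages with nonnegative weights, so it is an even overlap. By (8), $\bar h$ is a function of $Q$. By Lemma 3, every even overlap is then a function of $Q$, and $q^2$ is one of them.

In the same way, if $h$ is a site kernel then $q'=q-\alpha\bar h$ is an odd overlap for small $\alpha$. The identity
$$
q^2=\alpha^2\bar h^2+\bigl(2\alpha\bar h\,q'+q'^2\bigr)
$$
writes $q^2$ as a sum of two even overlaps. By (8), $|\bar h|$ is a function of $|q|$. Lemma 3 approximates the odd overlap $Qq$ in $L^1$ by such averages $\bar h$. Hence $Q|q|$ is a function of $|q|$, and so is $Q$ wherever $q\ne0$. Both functions are nondecreasing, because the joint support of $Q$ and $q^2$ is monotone.

It remains to return to finite volumes. The quantity $\mathbb E(Q^{(r)}-Q^{(r')})^2$ is a linear combination of expectations of even kernels, so it does not depend on the limit state. Letting $r'\to\infty$, we see that $\mathbb E(Q^{(r)}-Q)^2$ does not depend on the state either. It tends to zero as $r\to\infty$, and the same is true for $q$.

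The variables $X$ and $\tilde x$ are Lipschitz functions of the triples and vanish on the limiting ones. Every sequence of sizes has a subsequence that converges to a limit state. The last assertion follows, and the proof of the Theorem is complete.

We have shown that in an undiluted three-dimensional nearest-neighbor spin glass, the infinite-volume overlaps have the mean field geometry at every positive temperature. The multi-spin terms that earlier proofs add to the Hamiltonian are supplied here by rare arrangements of the atoms. The cubic lattice admits no such refinement, and the conjecture of [5] for that lattice requires a further idea. Whether $P$ is a point mass, as the droplet theory predicts, also remains undecided.
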